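\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\N}{\nabla}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\II}{II}

\begin{document}

\title[Regularity of collapsing Ricci flows]{The regularity of collapsing Ricci flows with bounded scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local $\eps$-regularity theorem for four-dimensional Ricci flow conjectured by Cheeger and Tian. On a parabolic ball where the scalar curvature is bounded above, smallness of the $L^2$ norm of curvature implies a pointwise curvature bound, with universal constants and no assumption on volume. The main step is a local backward pseudolocality theorem, valid in all dimensions, whose constants depend only on the dimension. As an application, an immortal flow on a closed four-manifold with scalar curvature $O(1/t)$ has curvature $O(1/t)$ outside a bounded number of balls of radius $\sqrt t$.
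\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g(t))$ be a solution to Ricci flow,
\begin{align*}
\del_t g=-2\Rc,
\end{align*}
on a closed connected manifold. We write $R$ for the scalar curvature, $d_t$ for the distance of $g(t)$, and $B(x,t,r)$ for its open metric balls. This paper concerns curvature estimates which remain valid however collapsed the solution is. The model is the following theorem on Einstein metrics.

\begin{thm}[\cite{CT} Theorem 0.8] \label{CTthm}
There are constants $\eps_0>0$ and $C$ with the following property. If $(M^4,g)$ is a complete Einstein manifold with $\Rc=\lambda g$, $|\lambda|\le 3$, and if $\int_{B(x,r)}|\Rm|^2\le\eps_0$ for some $r\le 1$, then $|\Rm|\le Cr^{-2}$ on $B(x,r/2)$.
\end{thm}

\noindent The point is that $\eps_0$ does not depend on the volume of the ball. Cheeger and Tian conjectured (\cite{CT} \S 11) that there are similar theorems for other equations, among them four-dimensional Ricci flow. These conjectures were studied by Ge and Jiang \cite{GJ}. They gave counterexamples for critical metrics and for Einstein metrics in higher dimensions, and proved the statement for shrinking solitons (see also Huang \cite{Huang}). They reduced the case of Ricci flow to a backward pseudolocality estimate, which they established in a global form, and so obtained a global version of the conjecture. To our knowledge the local statement has remained open, and it is our main result. An upper bound on the scalar curvature takes the place of the bound on the Einstein constant.

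\begin{defn}
A triple $(x,t,r)$ is \emph{tame} if the solution is defined on $[t-r^2,t]$ and
\begin{align*}
R\le r^{-2}\quad\text{on } B(x,t,r)\times[t-r^2,t].
\end{align*}
\end{defn}

\begin{thm} \label{mainthm}
There are universal constants $\eps>0$ and $C$ with the following property. Let $(M^4,g(t))$ be a closed solution to Ricci flow, let $(x_0,t_0,r)$ be tame, and set $B=B(x_0,t_0,r)$. Suppose that either
\begin{align} \label{slice}
\int_B|\Rm|^2\,dV_{t_0}\le\eps
\end{align}
or
\begin{align} \label{spacetime}
r^{-2}\int_{t_0-r^2}^{t_0}\int_B|\Rm|^2\,dV_t\,dt\le\eps .
\end{align}
Then $|\Rm|\le Cr^{-2}$ on $B(x_0,t_0,r/2)\times[t_0-r^2/C,t_0]$.
\end{thm}

\begin{rmk}
Tameness cannot be omitted. The product of a shrinking round $S^2$ with a flat torus is an ancient solution. At a time as close to extinction as we please, it satisfies (\ref{slice}) and (\ref{spacetime}) with $r=1$ if the torus is small enough.
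\end{rmk}

The obstacle to Theorem \ref{mainthm} is that a curvature bound at one time must be propagated into the past before any smoothing estimate applies. Bamler and Zhang \cite{BZ} did this for flows with bounded scalar curvature, with constants depending on the entropy of the initial metric. Bamler \cite{Bamler2} later removed the hypothesis on scalar curvature, assuming a lower bound on the volume of the ball. Both results thus require noncollapsing, as do the regularity theories for bounded scalar curvature in \cite{BZ}, \cite{Simon}. We show that the theorem of Bamler and Zhang holds without it, in every dimension.

\begin{thm} \label{backward}
There is $\delta=\delta(n)\in(0,\frac12]$ with the following property. Let $(M^n,g(t))$ be a closed solution to Ricci flow and let $(x_0,t_0,r)$ be tame. If $|\Rm|(\cdot,t_0)\le r^{-2}$ on $B(x_0,t_0,r)$, then
\begin{align*}
|\Rm|\le(\delta r)^{-2}\quad\text{on } B(x_0,t_0,\delta r)\times[t_0-(\delta r)^2,t_0].
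\end{align*}
\end{thm}

\noindent The proof rests on a distance distortion estimate, again known in the noncollapsed case from \cite{BZ}.

\begin{thm} \label{distortion}
There are $a=a(n)\in(0,\frac12]$ and $C_0=C_0(n)$ with the following property. Let $(M^n,g(t))$ be a closed solution to Ricci flow, let $(x_0,t_0,r)$ be tame, and set $B=B(x_0,t_0,r)$. Then for $t_0-(ar)^2\le s\le t\le t_0$ and $y,z\in B$,
\begin{align*}
B(x_0,s,ar)\subset B,\qquad d_s(y,z)\le d_t(y,z)+2C_0\sqrt{t-s}.
\end{align*}
\end{thm}

\begin{rmk}
Our strategy comes from Streets' work on fourth order flows \cite{Streets}. He removes the Sobolev constant from smoothing estimates by rescaling at the point where a scale-invariant estimate fails worst, and pulling back by the exponential map. On this cover $L^2$ estimates become pointwise estimates, and the limit turns out to be flat, which is a contradiction. Here the scheme takes the following form.
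\begin{itemize}
\item On the cover, the $L^2$ estimate for $\Rc$ given by the evolution of $R$ becomes a pointwise bound for $\del_t\Rm$.
\item At a smallest scale where Theorem \ref{backward} fails, this bound is available at all smaller scales. It shows that the minimum of $|\Rm|^{-1/2}+u$ moves too slowly for the failure to occur. Here $u$ is a distance function evolved by the heat equation.
\item Theorem \ref{backward} then gives derivative estimates on a single time slice. With these we blow up a counterexample to Theorem \ref{mainthm} and show that the limit is flat.
\end{itemize}
The last step follows the Chern--Gauss--Bonnet argument of \cite{CT}. Other borrowed ideas are credited where they are used.
\end{rmk}

Theorem \ref{mainthm} shows that curvature can be large only near finitely many points.

\begin{cor} \label{concentration}
Let $(M^4,g(t))$ be a closed solution to Ricci flow with $R\le r^{-2}$ on $M\times[t-r^2,t]$. There is a set $\Sigma$ of at most $\eps^{-1}\int_M|\Rm|^2dV_t$ points such that, for a universal constant $C$,
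\begin{align*}
|\Rm|(x,t)\le C\left(r^{-2}+d_t(x,\Sigma)^{-2}\right)\quad\text{for all } x\in M.
\end{align*}
\end{cor}

Collapse is unavoidable in the study of long time behavior, and there we obtain the following.

\begin{cor} \label{immortal}
Let $(M^4,g(t))$ be a closed solution to Ricci flow on $[0,\infty)$ with $R\le K/t$ for some $K\ge2$. For all large $t$ one has $|\Rm|(\cdot,t)\le CK/t$ outside the union of at most $C\chi(M)$ balls of radius $\sqrt t$, where $C$ is universal. In particular, if $\chi(M)=0$ the solution is of type III.
\end{cor}

\begin{rmk}
It was recently announced that a closed Ricci flow with bounded scalar curvature has no finite time singularity in dimension four \cite{OA4}, and that this fails in high dimensions \cite{OAhigh}. Those results concern one flow on a finite time interval, which is noncollapsed by \cite{Perelman}. We do not use them.
\end{rmk}

The paper is organized as follows. Section \ref{distsec} contains the proof of Theorem \ref{distortion}. In section \ref{backsec} we prove the smoothing estimate on the cover and Theorem \ref{backward}. Section \ref{rigidsec} shows that the relevant blowup limits are flat. We prove Theorem \ref{mainthm} in section \ref{mainsec} and the corollaries in section \ref{corsec}.

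\section{Distance distortion} \label{distsec}

Unless indicated otherwise, constants depend only on $n$. If $(x,t,r)$ is tame then so is $(y,t,r')$ whenever $r'\le r$ and $B(y,t,r')\subset B(x,t,r)$. Also, the maximum principle gives
\begin{align} \label{lowerR}
R\ge-nr^{-2}\quad\text{on } M\times[t-r^2/2,t].
\end{align}

Write $\Box=\del_t-\Delta$, and let $P_{s,t}f$ be the value at time $t$ of the solution of $\Box u=0$ with $u(\cdot,s)=f$. We recall that $\Box R=2|\Rc|^2$, and that $\Box u=0$ implies
\begin{align} \label{bochner}
\Box|\N u|^2=-2|\N^2u|^2,\qquad \Box\Delta u=2\langle\Rc,\N^2u\rangle .
\end{align}
In particular $|\N P_{s,t}f|^2\le P_{s,t}|\N f|^2$, so a $1$-Lipschitz solution stays $1$-Lipschitz. If $w$ solves the conjugate heat equation $\del_tw=-\Delta w+Rw$, then
\begin{align} \label{duality}
\frac{d}{dt}\int fw\,dV=\int(\Box f)\,w\,dV .
\end{align}

The first lemma is a variant of an estimate in \cite{BZ}. It uses the upper bound for $R$ at one point only.

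\begin{lemma} \label{speed}
There is $C_0\ge1$ with the following property. Suppose $0<t-s\le r^2$ and $R\ge-r^{-2}$ on $M\times[s,t]$. Let $\Box u=0$, with $u(\cdot,s)$ $1$-Lipschitz. If $R(y,t)\le r^{-2}$, then
\begin{align*}
|\del_tu(y,t)|\le\frac{C_0}{2\sqrt{t-s}} .
\end{align*}
\end{lemma}

\begin{proof}
By approximation we may assume that $u$ is smooth. Let $\nu_\tau$ be the conjugate heat kernel measure based at $(y,t)$. Applying (\ref{duality}) to $|\N u|^2$ and to $R$ gives
\begin{align*}
\int_s^t\!\!\int|\N^2u|^2d\nu_\tau\,d\tau\le\tfrac12,\qquad \int_s^t\!\!\int|\Rc|^2d\nu_\tau\,d\tau\le r^{-2}.
\end{align*}
Applying it to $\Delta u$, we obtain for every $\tau\in[s,t)$
\begin{align*}
|\Delta u(y,t)|\le\int|\Delta u|\,d\nu_\tau+\sqrt2\,r^{-1}.
\end{align*}
The average over $\tau$ of the first term on the right is at most $\sqrt{n/(2(t-s))}$. The lemma follows.
\end{proof}

\noindent Consequently, if $R(y,\cdot)\le r^{-2}$ on all of $[s,t]$, then
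\begin{align} \label{osc}
|u(y,\tau)-u(y,\tau')|\le C_0\sqrt{t-s}\quad\text{for }\tau,\tau'\in[s,t].
\end{align}

The next lemma replaces noncollapsing by a comparison between two volumes, each of which may be arbitrarily small. It is in the spirit of Bamler's estimates of volume by the Nash entropy \cite{Bamler1}. We give a direct proof.

\begin{lemma} \label{volume}
Given $A\ge1$ there is $c=c(n,A)>0$ with the following property. Suppose $R\ge-1$ on $M\times[-2,0]$, and let $\Box u=0$ with $u(\cdot,-1)=d_{-1}(x,\cdot)$. If $u(y,0)\le A$ and $R(\cdot,0)\le1$ on $B(y,0,1)$, then
\begin{align*}
\Vol_0B(y,0,1)\ge c\Vol_{-1}B(x,-1,A).
\end{align*}
\end{lemma}

\begin{proof}
Set $\omega(\sigma)=\sigma^{-n}\Vol_0B(y,0,\sigma)$, and choose $\sigma\in(0,1]$ with $\omega(\sigma)\le2\inf_{(0,1]}\omega$. Let $\phi$ be a cutoff function supported in $B(y,0,\sigma)$ and equal to $1$ on $B(y,0,\sigma/2)$, with $|\N\phi|\le4/\sigma$. Let $w$ solve the conjugate heat equation with $w(\cdot,0)=\phi^2/\int\phi^2$, and set
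\begin{align*}
H(t)=\int w\log w\,dV,\qquad \mathcal F(t)=H'(t)=\int\left(\frac{|\N w|^2}{w}+Rw\right)dV .
\end{align*}
(To justify the computations at $t=0$, add a small constant to $\phi^2$ and let it tend to zero.) We estimate $H(-2)$ from both sides.

Since $\omega(\sigma)\le2\omega(\sigma/2)$, we have $\mathcal F(0)\le C\sigma^{-2}$. Perelman's inequality $\mathcal F'\ge\frac2n\mathcal F^2$ (\cite{Perelman} \S1) then yields $\mathcal F(-\tau)\le(\sigma^2/C+2\tau/n)^{-1}$. Jensen's inequality gives $H(0)\ge-\log\Vol_0B(y,0,\sigma)$. Integrating in time,
\begin{align} \label{Hlower}
H(-2)\ge-\log\omega(\sigma)-C .
\end{align}

For the upper bound let $f(\cdot,t)=P_{-2,t}(w(\cdot,-2))$. We use the log-Harnack inequality (cf.\ \cite{KS})
\begin{align} \label{logharnack}
P_{-2,-1}\big(\log w(\cdot,-2)\big)(z)\le\log f(z',-1)+\tfrac14d_{-1}(z,z')^2 .
\end{align}
To prove it, let $\gamma:[-2,-1]\to M$ be a minimizing $g(-1)$-geodesic from $z$ to $z'$, and set $\Phi(\tau)=P_{\tau,-1}(\log f(\cdot,\tau))(\gamma(\tau))$. Since $\Box\log f=|\N\log f|^2$, we have $\Phi'\ge G^2-|\gamma'|G\ge-\frac14|\gamma'|^2$, where $G^2=P_{\tau,-1}|\N\log f|^2$. Integrating gives (\ref{logharnack}).

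As $R\ge-1$, we have $\int f\,dV_{-1}\le e$. So we may choose $z'\in B(x,-1,A)$ with $f(z',-1)\le e/\Vol_{-1}B(x,-1,A)$. Integrate (\ref{logharnack}) in $z$ against $w(\cdot,-1)$. By (\ref{duality}) the left side becomes $H(-2)$, and so
\begin{align*}
H(-2)\le1-\log\Vol_{-1}B(x,-1,A)+\tfrac14\int(A+u)^2w\,dV_{-1}.
\end{align*}
Since $\Box u^2=-2|\N u|^2\ge-2$, and $0\le u(\cdot,0)\le A+1$ on the support of $\phi$, we have $\int u^2w\,dV_{-1}\le(A+1)^2+2$. Comparing with (\ref{Hlower}) gives $\omega(\sigma)\ge c\Vol_{-1}B(x,-1,A)$. Finally $\omega(1)\ge\omega(\sigma)/2$.
\end{proof}

We combine this with a packing argument as in \cite{BZ}.

\begin{prop} \label{barrier}
Given $A\ge1$ there is $\Lambda=\Lambda(n,A)\ge A$ with the following property. Suppose $R\ge-r^{-2}$ on $M\times[t-2r^2,t]$ and $R\le r^{-2}$ on $B(x,t,\Lambda r)\times[t-r^2,t]$. Let $\Box u=0$ with $u(\cdot,t-r^2)=d_{t-r^2}(x,\cdot)$. Then there is a ball $D=B(x,t,\lambda r)$, with $0<\lambda<\Lambda$, such that
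\begin{align*}
u\ge Ar\quad\text{on }\del D\times[t-r^2,t].
\end{align*}
\end{prop}

\begin{proof}
We may assume $r=1$ and $t=0$. Suppose $2N+1\le\Lambda$, and that for each $j=1,\dots,N$ there is a point $y_j$ with $d_0(x,y_j)=2j$ and $u(y_j,0)\le A+C_0$. The balls $B(y_j,0,1)$ are disjoint, and $|R|\le1$ on them for all times in $[-1,0]$. By (\ref{osc}) they lie in $B(x,-1,A')$, where $A'=A+2C_0+1$. Hence Lemma \ref{volume} gives
\begin{align*}
\Vol_{-1}B(x,-1,A')\ge e^{-1}\sum_j\Vol_0B(y_j,0,1)\ge e^{-1}c(n,A')\,N\Vol_{-1}B(x,-1,A').
\end{align*}
This bounds $N$ in terms of $n$ and $A$. So if $\Lambda$ is large there is $j$ with $2j+1\le\Lambda$ such that $u(\cdot,0)>A+C_0$ on the (possibly empty) sphere $\{d_0(x,\cdot)=2j\}$. Take $\lambda=2j$ and apply (\ref{osc}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{distortion}]
Assume $r=1$ and $t_0=0$. Let $A=C_0+1$ and $a=\min\{\Lambda(n,A)^{-1},(2\sqrt n)^{-1}\}$. By (\ref{lowerR}), Proposition \ref{barrier} applies at $(x_0,0)$ with radius $a$, and gives $u$ and $D\subset B$. For $s\in[-a^2,0]$ the function $u(\cdot,s)$ is $1$-Lipschitz, at most $C_0a$ at $x_0$, and at least $(C_0+1)a$ on $\del D$. Thus $B(x_0,s,a)\subset D\subset B$.

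For the second claim let $\Box v=0$ with $v(\cdot,s)=d_s(y,\cdot)$. Applying (\ref{osc}) at $z$ and at $y$,
\begin{align*}
d_s(y,z)\le v(z,t)+C_0\sqrt{t-s}&\le v(y,t)+d_t(y,z)+C_0\sqrt{t-s}\\
&\le d_t(y,z)+2C_0\sqrt{t-s}. \qedhere
\end{align*}
\end{proof}

\section{Smoothing estimates and backward pseudolocality} \label{backsec}

Define the \emph{curvature radius}
\begin{align*}
\rho(x,t)=\sup\left\{r>0:\ |\Rm|(\cdot,t)\le r^{-2}\text{ on }B(x,t,r)\right\}.
\end{align*}
It is $1$-Lipschitz in $x$. We begin with the estimate on the cover. Estimates of this type are due to B.~Wang \cite{Wang} and Bamler--Zhang \cite{BZ}. Following \cite{Streets}, we prove it with no reference to the injectivity radius.

\begin{lemma} \label{cover}
Suppose $|\Rm|\le q^{-2}$ and $|R|\le K$ on $B(z,t,q)\times[t-q^2,t]$. Then at $(z,t)$,
\begin{align*}
|\N^k\Rm|\le C_kq^{-2-k},\qquad|\N^k\Rc|\le C_k\sqrt K\,q^{-1-k},
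\end{align*}
and, if $\Rm(z,t)\ne0$, also $\big|\del_t|\Rm|\big|\le C\sqrt K\,q^{-3}$.
\end{lemma}

\begin{proof}
Assume $q=1$. Shi's local estimates (\cite{Hamilton} \S13) bound all derivatives of curvature on $B(z,t,\frac12)\times[t-\frac12,t]$. Pull the solution back by the exponential map of $g(t)$ at $z$ to a ball $B_c\subset T_zM$ of a small dimensional radius $c$. On $B_c\times[t-\frac12,t]$ the lifted metrics are uniformly equivalent to the Euclidean metric, and their coefficients are bounded in every $C^k$.

Multiply $\Box R=2|\Rc|^2$ by a fixed cutoff function vanishing near the parabolic boundary of this cylinder, and integrate by parts. Since $|R|\le K$ and $R^2\le CK$, the integral of $|\Rc|^2$ over $B_{c/2}\times[t-\frac14,t]$ is at most $CK$. The Ricci tensor solves the linear parabolic system $\Box\Rc=\Rm*\Rc$, so interior estimates give the bound on $\N^k\Rc$. The last claim follows from $\del_t\Rm=\N^2\Rc+\Rm*\Rc$, where $\N^2\Rc$ stands for a linear combination of second derivatives.
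\end{proof}

The next observation selects points at which the curvature controls the curvature radius. We set $|\Rm|^{-1/2}=\infty$ where $\Rm=0$.

\begin{lemma} \label{minimizer}
Let $D$ be an open subset of a closed Riemannian manifold and let $u\ge0$ be $1$-Lipschitz. Suppose the minimum of $|\Rm|^{-1/2}+u$ over $\overline D$ is attained at $z$ and is less than $\inf_{\del D}u$. Set $q=|\Rm|^{-1/2}(z)$. Then $B(z,q)\subset D$, and $|\Rm|\le4q^{-2}$ on $B(z,q/2)$.
\end{lemma}

\begin{proof}
We have $z\in D$, and $u<u(z)+q<\inf_{\del D}u$ on $B(z,q)$. This gives the first claim. On $B(z,q/2)$ minimality gives $|\Rm|^{-1/2}\ge q+u(z)-u\ge q/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{backward}]
Assume $r=1$ and $t_0=0$, and let $U=B(x_0,0,1)$. Then $|R|\le n$ on $U\times[-\frac12,0]$. Set
\begin{align*}
A=2C_0+3,\qquad\kappa=\Lambda(n,A)^{-1}.
\end{align*}
Call $(y,t,r)$ \emph{bad} if $\rho(y,t)\ge r$ but $|\Rm|(y,s)>(\kappa r)^{-2}$ for some $s\in[t-(\kappa r)^2,t]$. We claim that the following holds for a small constant $\eta=\eta(n)\le a/4$.

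\medskip\noindent\emph{Claim.} If $(y,t,r)$ is bad, with $r\le\eta$, $t\ge-a^2/2$ and $d_t(x_0,y)\le a/2$, then there is a bad triple $(y',t',r')$ with
\begin{align*}
r'\le r/2,\qquad t'\in[t-r^2,t],\qquad d_{t'}(x_0,y')\le d_t(x_0,y)+(1+2C_0)r .
\end{align*}

Suppose there is no such triple. By Theorem \ref{distortion}, $B(y,t,r)\subset U$. So Proposition \ref{barrier} applies at $(y,t)$ with radius $\hat r=\kappa r$. It gives a function $u\ge0$ and a ball $D$ with $\overline D\subset B(y,t,r)$, such that $u\ge A\hat r$ on $\del D\times[t-\hat r^2,t]$. Define
\begin{align*}
m(\tau)=\min_{\overline D}\left(|\Rm|^{-1/2}+u\right)(\cdot,\tau),
\end{align*}
a continuous function with values in $(0,\infty]$. Since $\rho(y,t)\ge r$ we have $m(t)\ge r\ge A\hat r$. At the time $s$ in the definition of badness, (\ref{osc}) gives $u(y,s)\le C_0\hat r$, and hence $m(s)<(C_0+1)\hat r$.

Let $\tau\in(s,t)$ be a time with $m(\tau)<A\hat r$, and take $z$ and $q$ as in Lemma \ref{minimizer}. Then $q<A\hat r\le r$. Every $z'\in B(z,\tau,q/4)$ lies in $D$ and has $\rho(z',\tau)\ge q/4$. Moreover, Theorem \ref{distortion} gives
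\begin{align*}
d_\tau(x_0,z')\le d_t(x_0,z')+2C_0\hat r\le d_t(x_0,y)+(1+2C_0)r .
\end{align*}
By assumption, therefore, $(z',\tau,q/4)$ is not bad. It follows that $|\Rm|\le(\kappa q/4)^{-2}$ on $B(z,\tau,q/4)\times[\tau-(\kappa q/4)^2,\tau]$. Lemma \ref{cover}, with radius $\kappa q/4$ and $K=n$, gives $\big|\del_\tau|\Rm|\big|\le Cq^{-3}$ at $(z,\tau)$. Since $|\Rm|(z,\tau)=q^{-2}$, this means
\begin{align*}
\left|\del_\tau|\Rm|^{-1/2}\right|(z,\tau)\le C_1
\end{align*}
for a dimensional constant $C_1$. Together with Lemma \ref{speed}, this bounds the upper right Dini derivative of $m$:
\begin{align*}
D^+m(\tau)\le C_1+\frac{C_0}{2\sqrt{\tau-(t-\hat r^2)}} .
\end{align*}
Choose $\eta\le C_1^{-1}$. Integrating from $s$, we find that as long as $m<A\hat r$ we have in fact
\begin{align*}
m<(C_0+1)\hat r+C_1\hat r^2+C_0\hat r\le(A-1)\hat r .
\end{align*}
By continuity $m(t)\le(A-1)\hat r$. This contradiction proves the claim.

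\medskip
Now decrease $\eta$ so that $2(1+2C_0)\eta\le a/4$, and suppose $(y,0,\eta)$ is bad for some $y\in B(x_0,0,a/4)$. Summing geometric series shows that the claim can be applied indefinitely. This produces bad triples with radii tending to zero, which is impossible because the curvature is bounded on $M\times[-1,0]$. On the other hand $\rho(y,0)\ge\eta$ by hypothesis. Hence $|\Rm|(y,s)\le(\kappa\eta)^{-2}$ for all $s\in[-(\kappa\eta)^2,0]$, and the theorem holds with $\delta=\kappa\eta$.
\end{proof}

We can now feed Theorem \ref{backward} back into Lemma \ref{cover}, and obtain estimates which involve only one time slice.

\begin{cor} \label{sliceest}
Let $(z,t,r)$ be tame and set $\sigma=\min\{\rho(z,t),r\}$. Then at $(z,t)$,
\begin{align*}
|\N^k\Rm|\le C_k\sigma^{-2-k},\qquad|\Rc|\le Cr^{-1}\sigma^{-1},
\end{align*}
and, if $\Rm(z,t)\neq0$, also $\big|\del_t|\Rm|\big|\le Cr^{-1}\sigma^{-3}$.
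\end{cor}

\begin{proof}
Apply Theorem \ref{backward} to $(z,t,\sigma)$. Then use Lemma \ref{cover} with $q=\delta\sigma$ and $K=nr^{-2}$.
\end{proof}

The same quantity $m$ also propagates curvature bounds forward in time.

\begin{prop} \label{forward}
Given $0<b\le a/8$ there is $\theta=\theta(n,b)\in(0,a^2]$ with the following property. If $(x_0,0,1)$ is tame and $\rho(x_0,s)\ge b$ for some $s\in[-\theta,0]$, then $|\Rm|(x_0,0)\le16b^{-2}$.
\end{prop}

\begin{proof}
Let $\Box u=0$ with $u(\cdot,s)=d_s(x_0,\cdot)$, let $D=B(x_0,s,a/2)$, and define $m(\tau)$ as above. Then $m(s)\ge b$. By Theorem \ref{distortion}, $\overline D\subset B(x_0,0,1)$. If $C_0\sqrt\theta\le b/4$, then (\ref{osc}) gives $u\ge3a/8$ on $\del D\times[s,0]$ and $u(x_0,0)\le b/4$.

Suppose $m(\tau)<b$, and take $z$ and $q<b$ as in Lemma \ref{minimizer}. Since $u(z,\tau)<a/8$, we have $B(z,\tau,a/4)\subset D$, so $(z,\tau,a/4)$ is tame. Also $\rho(z,\tau)\ge q/2$. Corollary \ref{sliceest} then gives $\big|\del_\tau|\Rm|^{-1/2}\big|(z,\tau)\le C_2$. So as $\tau$ decreases, and while $m<b$, the function $m$ grows at a rate at most $C_2+\frac12C_0(\tau-s)^{-1/2}$.

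Choose $\theta$ with $C_2\theta+C_0\sqrt\theta\le b/4$. If $m(0)<b/2$ we would get $m(s)\le3b/4$, which is false. Hence $|\Rm|^{-1/2}(x_0,0)\ge b/2-u(x_0,0)\ge b/4$.
\end{proof}

\section{A flatness result for blowup sequences} \label{rigidsec}

In this section there is no flow, and $n=4$. The argument is that of Cheeger and Tian \cite{CT}. We give it in full because our metrics are not Einstein. It is shorter here, since the curvature is bounded on larger and larger balls and no $F$-structure is needed.

We use three tools. The first is the Chern--Gauss--Bonnet formula for a compact smooth domain $\Omega$,
\begin{align} \label{GB}
\chi(\Omega)=\frac1{32\pi^2}\int_\Omega\left(|\Rm|^2-4|\Rc|^2+R^2\right)+\int_{\del\Omega}T,
\end{align}
where $T=\frac1{2\pi^2}\det\II+O(|\Rm||\II|)$ and $\II$ is positive for a convex boundary. The second is the chopping theorem.

\begin{thm}[\cite{CG} Theorem 0.1] \label{chop}
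Let $(M^n,h)$ be complete with sectional curvature in $[-1,1]$. Let $X\subset M$, and let $X_1$ be its $1$-neighborhood. There is a smooth domain $\Omega$ with $X\subset\Omega\subset X_1$ such that $|\II_{\del\Omega}|\le C(n)$ and $\Area(\del\Omega)\le C(n)\Vol(X_1\setminus X)$.
\end{thm}

The third is mollification. For a function $\psi$ and a smooth radial probability density $\zeta_\sigma$ on $\mathbb R^4$ supported in the ball of radius $\sigma$, set
\begin{align} \label{mollify}
\psi_\sigma(z)=\int_{T_zM}\psi(\exp_zv)\,\zeta_\sigma(v)\,dv .
\end{align}
This operation commutes with lifting by the exponential map. On a lifted ball of bounded geometry it is an integral operator with a smooth kernel, which depends continuously on the metric.

\begin{prop} \label{flat}
Let $(M_i^4,h_i,y_i)$ be closed pointed Riemannian manifolds. Suppose there are constants $C_k$ such that for every $L\ge1$ the following hold on $B(y_i,L)$, for all large $i$:
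\begin{enumerate}
\item $|\Rm|\le4$, and $\sup|\Rc|\to0$ as $i\to\infty$;
\item $|\N^k\Rm|\le C_k\min\{\rho,L\}^{-2-k}$ for all $k$;
\item $\int_{B(y_i,L)}|\Rm|^2\le\eps_0$, where $\eps_0$ is the constant of Theorem \ref{CTthm}.
\end{enumerate}
Then it is impossible that $|\Rm|(y_i)=1$ for all $i$.
\end{prop}

\begin{proof}
Suppose $|\Rm|(y_i)=1$. We pass to subsequences freely, write $B_L=B(y_i,L)$ and $d=d(y_i,\cdot)$, and take $i$ large depending on $L$. By (1), $\rho\ge\frac12$ on $B_L$ and the Bishop--Gromov inequality holds there with errors tending to zero. Constants may depend on the $C_k$, but not on $L$.

Let $v_i=\Vol B_1$. If $v_i$ is bounded away from zero, the sequence converges smoothly to a complete Ricci flat manifold with $\int|\Rm|^2\le\eps_0$. Theorem \ref{CTthm}, applied to its rescalings, shows that the limit is flat, a contradiction. So assume $v_i\to0$, and define
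\begin{align*}
V(L)=\lim_{i\to\infty}\frac{\Vol B_L}{v_i},\qquad E(L)=\lim_{i\to\infty}\frac1{v_i}\int_{B_L}|\Rm|^2 .
\end{align*}
Then $V(L)/L^4$ is nonincreasing and $E\le16V$. By (2) and volume comparison, $E(1)>0$.

\medskip\noindent\emph{Step 1: the curvature radius.} We claim that if $z\in B_{2L}$ and $\sigma=\rho(z)\le L$, then
\begin{align} \label{energyball}
\int_{B(z,2\sigma)}|\Rm|^2\ge c\,\sigma^{-4}\Vol B(z,2\sigma).
\end{align}
Let $z'$ maximize $|\Rm|\,(2\sigma-d(z,\cdot))^2$ on $B(z,2\sigma)$. By the definition of $\rho$ the maximum is at least $1$. Set $q=|\Rm|^{-1/2}(z')$. Then $B(z',q)\subset B(z,2\sigma)$, and $|\Rm|\le4q^{-2}$ on $B(z',q/2)$. By (2), $|\Rm|\ge\frac12q^{-2}$ on $B(z',cq)$. By volume comparison this ball has volume at least $c(q/\sigma)^4\Vol B(z,2\sigma)$, and (\ref{energyball}) follows.

By (\ref{energyball}) and the Vitali covering lemma, $\Vol(B_{2L}\cap\{\rho<s\})\le Cs^4\int_{B_{4L}}|\Rm|^2$ for $s\le L$. Integrating in $s$, we find for $\bar\rho=\min\{\rho,L\}$ that
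\begin{align} \label{weaktype}
\int_{B_{2L}}\bar\rho^{-3}\le CL^{-3}\Vol B_{4L}+C(\Vol B_{4L})^{\frac14}\left(\int_{B_{4L}}|\Rm|^2\right)^{\frac34}.
\end{align}

\medskip\noindent\emph{Step 2: chopping.} Let $\tilde\rho=\min\{\bar\rho,\max\{\mu_i,4L-d\}\}$, where $\mu_i>0$ is very small. This function is $1$-Lipschitz and equals $\bar\rho$ on $B_{3L}$. For $\mu_i$ small enough, $|\N^k\Rm|\le C\tilde\rho^{-2-k}$ on all of $M_i$ for $k\le4$.

Cover $M_i$ by balls $B(z_j,\tilde\rho(z_j)/100)$ whose triples have bounded overlap. Mollifying tent functions by (\ref{mollify}) gives cutoff functions $\phi_j$, equal to $1$ on these balls and supported in their triples, with $|\N^k\phi_j|\le C\tilde\rho^{-k}$ for $k\le2$. Then $f=\sum\tilde\rho(z_j)\phi_j$ is comparable to $\tilde\rho$ and satisfies $|\N f|+f|\N^2f|\le C$. Hence for a large constant $C_*$ the metric $\hat h=C_*f^{-2}h_i$ has sectional curvature in $[-1,1]$, and the $\hat h$-unit ball about any point $z$ lies in $B(z,\tilde\rho(z)/10)$.

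For $\ell\in[L,\frac32L]$, the $\hat h$-unit neighborhood of $X=\{d\le\ell\}$ satisfies
\begin{align*}
X_1\setminus X\subset\{\ell<d<\ell+\tilde\rho/10\}\subset B_{2L}.
\end{align*}
Averaging over $\ell$, we can choose it so that $\Vol_{\hat h}(X_1\setminus X)\le CL^{-1}\int_{B_{2L}}\bar\rho^{-3}$. Theorem \ref{chop} now gives a domain $\Omega_i$ with $B_L\subset\Omega_i\subset B_{2L}$. In the metric $h_i$ its boundary has $|\II|\le C/\bar\rho$, and so
\begin{align} \label{boundaryterm}
\int_{\del\Omega_i}|T|\le C\Area_{\hat h}(\del\Omega_i)\le CL^{-1}\int_{B_{2L}}\bar\rho^{-3}.
\end{align}

For fixed $L$, every term on the right of (\ref{GB}) is thus $O(v_i)$. As $\chi(\Omega_i)$ is an integer, it vanishes for large $i$. Divide (\ref{GB}) by $v_i$, use (\ref{weaktype}) and (\ref{boundaryterm}), and let $i\to\infty$. In terms of $e(L)=\max\{1,L^4E(L)/V(L)\}$ the result is
\begin{align*}
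e(L)\le C\,e(4L)^{\frac34}.
\end{align*}
Iterating gives $e(L)\le C^4e(4^kL)^{(3/4)^k}$. Since $e(L)\le16L^4$, we may let $k\to\infty$ and conclude that $e$ is bounded. Thus
\begin{align*}
0<E(1)\le E(L)\le C\,V(L)/L^4\quad\text{for all }L\ge1 .
\end{align*}
It follows that $V(L)/L^4$ has a positive limit as $L\to\infty$, and that $E$ is bounded.

\medskip\noindent\emph{Step 3: the cone at infinity.} Take $L_j\to\infty$, choose $i_j$ large depending on $L_j$, and rescale $h_{i_j}$ by $L_j^{-2}$. From now on all quantities refer to the rescaled metrics $k_j$. Set $w_j=\Vol B_1$. By Step 2 we can arrange that $w_j\to0$, that $\sup_{B_{10}}|\Rc|\to0$, that $w_j^{-1}\Vol B_s\to s^4$ for $0<s\le10$, and that
\begin{align} \label{coneenergy}
cw_j\le\int_{B_{1/2}}|\Rm|^2\le\int_{B_{10}}|\Rm|^2\le Cw_j,\qquad\int_{B_{10}\setminus B_{1/10}}|\Rm|^2=o(w_j).
\end{align}
Here $c$ and $C$ are positive and independent of $j$. By (\ref{energyball}) and volume comparison, $\rho\ge\frac1{10}$ on $\{\frac12\le d\le2\}$ for large $j$. Then (2) and (\ref{coneenergy}) show that $\Rm\to0$ uniformly on this annulus.

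By Laplacian comparison, $\mathfrak m_j=(4+o(1))\,dV-\Delta(d^2/2)$ is a nonnegative measure on $B_{10}$. For $\psi\ge0$ smooth and compactly supported in $(0,10)$,
\begin{align*}
\frac1{w_j}\int\psi(d)\,d\mathfrak m_j=\frac1{w_j}\int\big(4\psi(d)+d\,\psi'(d)\big)dV+o(1)\longrightarrow4\int(s^4\psi)'\,ds=0 .
\end{align*}
So the mass of $\mathfrak m_j$ on the annulus is $o(w_j)$.

Let $z_j$ be any points with $\frac34\le d(z_j)\le\frac32$, and lift by $\exp_{z_j}$ to the ball of radius $\frac1{20}$ in the tangent space. The lifted metrics converge smoothly to the Euclidean metric, and the lifts of $d$ subconverge uniformly to a $1$-Lipschitz function $d_\infty$. Set $s=\frac1{100}$. By lifting paths, the number of preimages in the $s$-ball of any point is at most the number of preimages in the $3s$-ball of any point of $B(z_j,s)$. It is therefore at most $C/\Vol B(z_j,s)\le C/w_j$. Hence the mass of the lift of $\mathfrak m_j$ on the $s$-ball tends to zero.

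It follows that $F=d_\infty^2/2$ solves $\Delta F=4$ on the $s$-ball, and in particular is smooth. Lifting minimizing geodesics to the base point shows that $|\N d_\infty|=1$, that is, $|\N F|^2=2F$. Bochner's formula gives $|\N^2F|^2=\Delta F=4$. As $\N^2F$ has trace $4$, it is the identity.

Let $F_j$ be the mollification (\ref{mollify}) of $d^2/2$ at scale $\frac1{1000}$. In Euclidean space, mollifying $F$ only adds a constant smaller than $10^{-6}$. Since the points $z_j$ were arbitrary, we have uniformly on $\{\frac34\le d\le\frac32\}$ that
\begin{align*}
|F_j-d^2/2|\le10^{-3}\ \text{ for large } j,\qquad|\N F_j|-d\to0,\qquad\N^2F_j-k_j\to0 .
\end{align*}
By the coarea formula there is $c_j\in[\frac12,\frac34]$ such that the smooth domain
\begin{align*}
\Omega_j=B_{4/5}\cup\{\tfrac34\le d\le\tfrac32,\ F_j\le c_j\}
\end{align*}
has $\Area(\del\Omega_j)\le Cw_j$. Along its boundary $\II$ is close to $d^{-1}$ times the identity and $\Rm\to0$. So $0<T\le C$ there for large $j$. Now (\ref{GB}) and (\ref{coneenergy}) give
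\begin{align*}
cw_j-o(w_j)\le\chi(\Omega_j)\le Cw_j .
\end{align*}
For large $j$ the integer $\chi(\Omega_j)$ therefore lies strictly between $0$ and $1$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{mainthm}} \label{mainsec}

We first outline the argument. If the curvature were large at the final time, we could rescale at a point where it is almost maximal on a large ball. Nothing is assumed about the curvature at earlier times, but Corollary \ref{sliceest} still controls all of its derivatives and shows that the Ricci curvature tends to zero. Proposition \ref{flat} rules out such a sequence. The case of (\ref{spacetime}) is then reduced to that of (\ref{slice}) at an earlier time.

\begin{proof}
Assume $r=1$ and $t_0=0$. We first show that there is a universal $C$ such that
\begin{align} \label{center}
(x_0,0,1)\text{ tame},\quad\int_{B(x_0,0,1)}|\Rm|^2dV_0\le\eps_0\quad\Longrightarrow\quad|\Rm|(x_0,0)\le C .
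\end{align}
If not, there are solutions $(M_i,g_i(t))$ and points $x_i$ satisfying the hypotheses, with $|\Rm|(x_i,0)\to\infty$. Let $y_i$ maximize $|\Rm|(\cdot,0)\,(\frac12-d_0(x_i,\cdot))^2$ on $B(x_i,0,\frac12)$. Set
\begin{align*}
Q_i=|\Rm|(y_i,0),\qquad L_i=\tfrac12Q_i^{1/2}\big(\tfrac12-d_0(x_i,y_i)\big),\qquad h_i=Q_i\,g_i(0).
\end{align*}
Then $Q_i\to\infty$ and $L_i\to\infty$. The metric $h_i$ has $|\Rm|(y_i)=1$, and $|\Rm|\le4$ on its ball of radius $L_i$ about $y_i$.

This ball lies in $B(x_i,0,\frac12)$, so $(z,0,\frac12)$ is tame for each of its points $z$. In the rescaled solution the tame radius is $\frac12Q_i^{1/2}$, which tends to infinity. Corollary \ref{sliceest} therefore gives, for fixed $L$ and large $i$,
\begin{align*}
|\N^k\Rm|\le C_k\min\{\rho,L\}^{-2-k},\qquad|\Rc|\le CQ_i^{-1/2}\quad\text{on }B_{h_i}(y_i,L).
\end{align*}
The integral of $|\Rm|^2$ is scale invariant. So all hypotheses of Proposition \ref{flat} hold, and this contradiction proves (\ref{center}).

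Next we show that the conclusion of (\ref{center}) also holds, with another $C$, if $(x_0,0,1)$ is tame and (\ref{spacetime}) holds with a small universal $\eps_1$ in place of $\eps$. Let $U=B(x_0,0,1)$. Suppose $s\in[-a^2,0]$ is a time with $\int_U|\Rm|^2dV_s\le\eps_0$. By Theorem \ref{distortion}, $B(x_0,s,a)\subset U$. So $(y,s,a/2)$ is tame for each $y\in B(x_0,s,a/2)$, and (\ref{center}) bounds $|\Rm|(y,s)$. Hence $\rho(x_0,s)\ge b$ for a universal $b\le a/8$. Take $\theta=\theta(4,b)$ from Proposition \ref{forward}, and set $\eps_1=\theta\eps_0$. Then a time $s$ as above exists in $[-\theta,0]$, and Proposition \ref{forward} gives $|\Rm|(x_0,0)\le16b^{-2}$.

Finally set $\eps=\eps_1/16$. For each $y\in B(x_0,0,\frac34)$ the triple $(y,0,\frac14)$ is tame and satisfies one of the two smallness conditions just treated. Hence $|\Rm|(\cdot,0)\le C$ on $B(x_0,0,\frac34)$. Theorem \ref{backward}, applied with a small universal radius at each point of $B(x_0,0,\frac12)$, extends this bound to a definite interval of earlier times.
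\end{proof}

\section{Curvature concentration and immortal solutions} \label{corsec}

\begin{proof}[Proof of Corollary \ref{concentration}]
We work at time $t$. Let $s(x)$ be the largest $s\le r$ with $\int_{B(x,t,s)}|\Rm|^2\le\eps$. This is a positive $1$-Lipschitz function, and Theorem \ref{mainthm} gives $|\Rm|(x,t)\le Cs(x)^{-2}$. If $s(x)<r$, the integral over $B(x,t,s(x))$ equals $\eps$.

Choose points $p_1,p_2,\dots$ inductively, where $p_j$ minimizes $s$ among all $x$ with $s(x)<r$ and $d_t(x,p_l)\ge s(x)+s(p_l)$ for $l<j$. The balls $B(p_j,t,s(p_j))$ are disjoint, so the process stops after at most $\eps^{-1}\int_M|\Rm|^2$ steps. Let $\Sigma$ be the set of these points. If $s(x)<r$, let $j$ be the first index with $d_t(x,p_j)<s(x)+s(p_j)$. Then $s(p_j)\le s(x)$ by minimality, and so $d_t(x,\Sigma)\le2s(x)$. The estimate follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{immortal}]
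We first bound the traceless Ricci tensor $\Rc^\circ$ by a standard computation (cf.\ \cite{FZZ}). By the maximum principle $\hat R=R+2/t$ is nonnegative. Set $I(t)=t^{-1}\int\hat R\,dV$. Then
\begin{align*}
\frac{d}{dt}\frac{\Vol_t M}{t^2}=-\frac It,\qqu\frac{dI}{dt}=\frac1t\int\left(2|\Rc^\circ|^2-\tfrac12\hat R^2\right)dV-\frac It .
\end{align*}
The first equation shows that $t^{-2}\Vol_tM$ is bounded for $t\ge1$ and that $\int_1^\infty I\,dt/t<\infty$. Since $\hat R\le(K+2)/t$, the function $I$ is bounded and $\int\hat R^2dV\le(K+2)I$. The second equation now gives
\begin{align*}
\int_1^\infty\!\!\int|\Rc^\circ|^2\,dV\,\frac{dt}t<\infty .
\end{align*}
Let $r^2=t/(2K)$. Every triple $(x,t,r)$ is tame. By (\ref{GB}) we have $\int|\Rm|^2=32\pi^2\chi(M)+4\int|\Rc^\circ|^2$, and hence
\begin{align*}
r^{-2}\int_{t-r^2}^t\!\int_M|\Rm|^2\,dV\,d\tau\longrightarrow32\pi^2\chi(M)\quad\text{as }t\to\infty .
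\end{align*}
Choose a maximal family of disjoint balls $B(p_j,t,r)$ for which (\ref{spacetime}) fails. For large $t$ there are at most $32\pi^2\chi(M)/\eps$ of them. If $x$ lies outside all the balls $B(p_j,t,2r)$, then (\ref{spacetime}) holds for $B(x,t,r)$, and Theorem \ref{mainthm} gives $|\Rm|(x,t)\le2CK/t$. Since $2r\le\sqrt t$, the corollary follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bamler1} R.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{Bamler2} R.~Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem{BZ} R.~Bamler, Q.~S.~Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017), 396--450.

\bibitem{CG} J.~Cheeger, M.~Gromov, \emph{Chopping Riemannian manifolds}, in Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52 (1991), 85--94.

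\bibitem{CT} J.~Cheeger, G.~Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006), 487--525.

\bibitem{FZZ} F.~Fang, Y.~Zhang, Z.~Zhang, \emph{Non-singular solutions to the normalized Ricci flow equation}, Math. Ann. 340 (2008), 647--674.

\bibitem{GJ} H.~Ge, W.~Jiang, \emph{$\eps$-regularity for shrinking Ricci solitons and Ricci flows}, Geom. Funct. Anal. 27 (2017), 1231--1256.

\bibitem{Hamilton} R.~Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II (1995), 7--136.

\bibitem{Huang} S.~Huang, \emph{$\eps$-regularity and structure of four-dimensional shrinking Ricci solitons}, Int. Math. Res. Not. (2020).

\bibitem{KS} E.~Kopfer, K.-T.~Sturm, \emph{Functional inequalities for the heat flow on time-dependent metric measure spaces}, J. Lond. Math. Soc. 104 (2021).

\bibitem{OA4} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint (2026), github.com/openai/math.

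\bibitem{OAhigh} OpenAI, \emph{A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint (2026), github.com/openai/math.

\bibitem{Perelman} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Simon} M.~Simon, \emph{Extending four dimensional Ricci flows with bounded scalar curvature}, Comm. Anal. Geom. 28 (2020).

\bibitem{Streets} J.~Streets, \emph{The long time behavior of fourth order curvature flows}, Calc. Var. Partial Differential Equations 46 (2013), 39--54.

\bibitem{Wang} B.~Wang, \emph{On the conditions to extend Ricci flow (II)}, Int. Math. Res. Not. (2012), 3192--3223.

\end{thebibliography}

\end{document}
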